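\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\bm{1}}

\title{Bipartite Stochastic Matching:\\ Beyond $1-1/e$ in the Known I.I.D. Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online bipartite matching in which an edge must be probed to learn whether it exists, a successful probe is binding, and each online vertex has a patience that limits its probes. For $n$ arrivals drawn i.i.d.\ from a known distribution, Borodin, MacRury and Rakheja proved a competitive ratio of $1-1/e$ against the optimal adaptive offline probing algorithm. We establish the following ratios against the same benchmark, each up to an additive loss of $n^{-1/2}$:
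\begin{enumerate}
\item A $0.667$ ratio for arbitrary edge weights, edge probabilities and patience values.
\item A (tight) ratio $c^*\in[0.7,0.703]$ for arbitrary edge weights, when each online vertex has unit patience, or full patience, or equal edge probabilities and arbitrary patience. This includes classical edge-weighted matching without probing, where the best known ratio was $0.662$.
\item A (tight) $1-e^{1-e}\approx0.8206$ ratio for offline vertex weights, with arbitrary edge probabilities and patience values.
\end{enumerate}
All three rest on a new relaxation. With Poisson arrivals, the benchmark is at most the expected value of a configuration LP whose offline capacities are independent exponential random variables. The proof uses the non-negativity of mixed volumes. The third result combines this relaxation with a scheduling theorem of D\"utting, Feldman and Molina.
\end{abstract}

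\tableofcontents

\section{Introduction}

In a stochastic probing problem, parts of the input can be learned only by testing them, and tests are limited. Matching problems of this kind arise when compatibility is settled by trying, as when a seller offers items to a buyer who will look at only a few. Chen et al.~\cite{Chen} introduced stochastic matching with patience constraints, and Bansal et al.~\cite{Bansal} introduced the online version studied here, in which one side of the graph arrives i.i.d.\ from a known distribution. We discuss the closest work as we go, and the rest in Appendix~\ref{app:related}.

After a sequence of improvements \cite{Bansal,AGM,BSSX20}, Borodin, MacRury and Rakheja~\cite{BMR} obtained a ratio of $1-1/e$ for arbitrary edge weights and patience values (see also \cite{BM,BGMS}). To our knowledge this is still the best ratio for arbitrary arrival rates, even with unit patience.

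More is known in the \emph{classical} case, where all edge probabilities are $0$ or $1$. With edge weights, the ratio has been raised to $0.645$ \cite{Yan24}, $0.650$ \cite{FQWZ} and $0.662$ \cite{Yan25}, and it cannot exceed $0.703$ \cite{HSY}. Without weights, D\"utting, Feldman and Molina~\cite{DFM} recently showed that the optimal ratio is $1-e^{1-e}$, matching the bound of Chierichetti et al.~\cite{CGPV}. They leave edge weights open.

We improve the $1-1/e$ ratio in its full generality, to a value above the classical record. For a class of inputs containing both unit and full patience, we determine the optimal asymptotic ratio.

\section{Preliminaries and Techniques}

A \textbf{known i.i.d.\ input} consists of a set $U$ of offline vertices, a finite set $V$ of \textbf{types}, and rates $r_v>0$ whose sum is an integer $n$. Type $v$ has edge probabilities $(p_{u,v})_{u\in U}$, weights $w_v=(w_{u,v})_{u\in U}\ge0$ and a \textbf{patience} $\ell_v$. There are $n$ online vertices, each independently of type $v$ with probability $r_v/n$. Each edge of each online vertex is \textbf{active} independently with its probability. When a vertex of type $v$ arrives, the algorithm sees its type and may probe up to $\ell_v$ of its edges. An active probed edge with both endpoints unmatched must join the matching. The goal is to maximize the expected weight of the matching.

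As in \cite{BMR}, we compare with the \textbf{committal benchmark}. This is the best algorithm that sees the types of all online vertices in advance and probes edges in any adaptive order, subject to patience and commitment. Let $\OPT_m$ be its expected value on $m$ i.i.d.\ arrivals, so our target is $\OPT_n$. In the classical case, $\OPT_n$ is the expected weight of a maximum matching.

We design our algorithms in the \textbf{Poisson model}, where type $v$ arrives during $[0,1]$ as an independent Poisson process of rate $r_v$. The total number of arrivals is $N\sim\mathrm{Poisson}(n)$. For a non-negative vector $x$, write $|x|$ for the sum of its coordinates.

\subsection{A Review of Our Technical Contributions}

The LP of \cite{BMR} gives every offline vertex capacity $1$. No ratio above $1-1/e$ can be proved against it: a single offline vertex with arrival rate $1$ has LP value $1$, but is matched with probability about $1-1/e$.

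Our first contribution is to show that the capacities may be replaced by independent exponential random variables. In the classical case this is known, and holds with equality \cite{DFM}. With probing, the benchmark gains both from knowing the types and from adapting to probe outcomes, and it is no longer the value of a matching problem. We expand the expected LP value in the Poisson basis. Minkowski's theorem on mixed volumes then shows that the coefficients dominate the benchmark's dynamic program.

Our second contribution concerns the algorithm. It re-solves the LP on the remaining offline vertices, and discards vertices so that each one disappears at a prescribed rate. The remaining set then has a product distribution at all times. The analysis becomes a comparison of one concave function under two distributions of capacities. Discarding is a form of the attenuation used in \cite{AGM,BSSX20}.

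\subsection{Defining the Relaxation}

A \textbf{string} for type $v$ is a possibly empty sequence $(u_1,\dots,u_k)$ of distinct offline vertices with $k\le\ell_v$. If we probe it in order until an active edge is found, then $u_i$ is matched with probability $p_{u_i,v}\prod_{j<i}(1-p_{u_j,v})$. These probabilities form the string's \textbf{match vector} in $\R_+^U$. Let $P_v$ be the convex hull of the match vectors. Every $x\in P_v$ has $|x|\le1$, and can be realized by probing a random string.

The polytope $P_v$ is downward closed. It suffices to check this below the match vector $x$ of one string. Given $0\le y\le x$, keep $u_i$ independently with probability $y_{u_i}/(p_{u_i,v}(1-\sum_{j<i}y_{u_j}))$, read as $0$ if $y_{u_i}=0$. The denominator is at least $x_{u_i}$, so this is a probability, and the random substring realizes $y$.

For capacities $C\in\R_+^U$, define
\begin{equation}\label{eq:LP}\tag{LP-cap}
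K(C):=\max\Big\{\sum_{v\in V}w_v\cdot z_v\ :\ z_v\in r_vP_v\ \ \forall v\in V,\quad \sum_{v\in V}z_v\le C\Big\}.
\end{equation}
The i.i.d.\ LP of \cite{BMR} is the case $C=\one$. By LP duality,
\begin{equation}\label{eq:dual}
K(C)=\min_{d\in\R_+^U}\Big\{C\cdot d+\sum_{v\in V}r_vf_v(d)\Big\},\qquad f_v(d):=\max_{x\in P_v}\,(w_v-d)\cdot x .
\end{equation}
The function $K$ is piecewise linear, concave and non-decreasing, and $K(0)=0$. Throughout, $\Theta=(\Theta_u)_{u\in U}$ is a vector of independent exponential random variables of mean $1$.

\begin{theorem}\label{thm:relax}
For every known i.i.d.\ input, $\E[\OPT_N]\le\E[K(\Theta)]$.
\end{theorem}

We prove this in Appendix~\ref{app:relax}. The next lemma, proved in Appendix~\ref{app:deferred}, returns us to exactly $n$ arrivals. Similar transfers appear in \cite{HS,Yan25,DFM}.

\begin{lemma}\label{lem:transfer}
If an online probing algorithm earns at least $c\,\E[K(\Theta)]$ in the Poisson model, where $0\le c\le1$, then an online probing algorithm earns at least $(c-n^{-1/2})\OPT_n$ on $n$ arrivals.
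\end{lemma}

\subsection{An Overview of Our Results}

\begin{enumerate}
\item Theorem~\ref{thm:general} gives the ratio $0.667-n^{-1/2}$ for arbitrary edge weights, probabilities and patience values. The proof in \cite{BMR} gives $1-(1-1/n)^n$, so the better of the two algorithms exceeds $1-1/e$ by an absolute constant for every $n$.
\item Theorem~\ref{thm:vertex} gives the optimal asymptotic ratio $1-e^{1-e}$ for offline vertex weights, with arbitrary probabilities and patience values.
\item Theorems~\ref{thm:subst} and~\ref{thm:hard} show that the optimal asymptotic ratio for edge weights and \emph{substitutable} types is a constant $c^*\in[0.7,0.703]$. Unit patience, full patience, and equal probabilities with any patience all give substitutable types.
\end{enumerate}
For edge weights and general types, a gap remains between $0.667$ and $c^*$.

\section{Arbitrary Patience Values and Edge Probabilities}

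\subsection{Defining the Probing Algorithm}

The algorithm has one parameter, a bounded measurable function $h:[0,1]\to\R_+$. It maintains a set $A$ of \textbf{live} offline vertices, all of them unmatched. For each $t$ and $A$, fix an optimal solution $z^{t,A}$ of \ref{eq:LP} with capacities $h(t)\one_A$.

\begin{algorithm}[H]
\caption{Re-solve and Discard}\label{alg:main}
\begin{algorithmic}[1]
\State Set $A\leftarrow U$.
\For{$t\in[0,1]$}
\If{a vertex of type $v$ arrives at time $t$}
\State Draw a random string over $A$ realizing $z_v^{t,A}/r_v$, and probe it in order.
\State If an edge to $u$ is active, match it, stop probing and remove $u$ from $A$.
\EndIf
\State Independently discard each $u\in A$ from $A$ at rate $h(t)-\sum_vz^{t,A}_{u,v}$.
\EndFor
\end{algorithmic}
\end{algorithm}

To implement the discards, give each live vertex a clock of rate $h(t)$. When it rings, discard the vertex with probability $1-\sum_vz^{t,A}_{u,v}/h(t)$. For fixed $h$, the algorithm then solves $O(n+|U|)$ LPs in expectation. Each can be solved in polynomial time with the separation oracle of \cite{BMR}, since the capacities affect only the objective of the dual.

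\begin{lemma}\label{lem:alg}
Let $a:[0,1]\to(0,1]$ be Lipschitz and non-increasing with $a(0)=1$, and set $h=-a'/a$. Suppose that for almost every $t$ we are given pairs $(I_u^t,C_u^t)\in\{0,1\}\times\R_+$, independent over $u\in U$, such that
\[
\Pb[I^t_u=1]=a(t),\qquad C^t_u=0\text{ whenever }I^t_u=0,\qquad \E[C^t_u]\le-a'(t).
\]
Then Algorithm~\ref{alg:main} earns at least $\int_0^1\E[K(C^t)]\,dt$ in expectation.
\end{lemma}

\begin{proof}
Whatever the current set $A$, a live vertex $u$ is matched at rate $\sum_vz^{t,A}_{u,v}$, and so leaves $A$ at total rate exactly $h(t)$. No two vertices leave together. These are the transition rates of $|U|$ independent deaths with hazard $h$. Hence $\one_A$ at time $t$ is distributed as $I^t$.

Reward accrues at rate $K(h(t)\one_A)$, so the expected reward is $\int_0^1\E[K(h(t)I^t)]\,dt$. By independence, $\E[C^t\mid I^t]\le h(t)I^t$. As $K$ is concave and non-decreasing, Jensen's inequality gives $\E[K(C^t)]\le\E[K(h(t)I^t)]$.
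\end{proof}

\subsection{Edge Weights}

\begin{theorem}\label{thm:general}
For a fixed explicit $h$, Algorithm~\ref{alg:main} earns at least $0.667\,\E[K(\Theta)]$ on every input. Hence there is an online probing algorithm which earns at least $(0.667-n^{-1/2})\OPT_n$ for arbitrary edge weights, edge probabilities and patience values.
\end{theorem}

In the proof, we pair the live vertices with small values of $\Theta_u$ at first, which keeps the load low. Later we pair them with large values.

\begin{proof}
Set $q=0.33$, $\theta_0=\ln(1/q)$ and $T=0.56$. Call $\theta$ \emph{high} if $\theta>\theta_0$ and \emph{low} otherwise. Then $\Theta_u$ is high with probability $q$, and its means given that it is high or low are, respectively,
\[
k_1=1+\theta_0=2.10866\ldots,\qquad k_2=\frac{1-qk_1}{1-q}=0.45394\ldots.
\]
Let $y(0)=0$, with $y'=1-k_1y$ on $[0,T]$ and $y'=1-k_2y$ on $[T,1]$. The function $y$ is increasing, and
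\begin{align*}
y(T)&=\frac{1-e^{-k_1T}}{k_1}=0.32863\ldots<q,\\
y(1)&=\frac1{k_2}-\Big(\frac1{k_2}-y(T)\Big)e^{-k_2(1-T)}=0.66797\ldots<1-q .
\end{align*}
Put $a=1-y$, and define $\beta(\theta,t)\in[0,1]$ by
\[
\beta(\theta,t)=\begin{cases}1-y(t)/q&\text{if $\theta$ is high and }t\le T,\\ 1-y(t)/(1-q)&\text{if $\theta$ is low and }t>T,\\ 1&\text{otherwise.}\end{cases}
\]
Then $\E[\beta(\Theta_u,t)]=a(t)$ and $\E[\Theta_u\beta(\Theta_u,t)]=-a'(t)$. Integrating the two differential equations gives
\[
\int_0^1\beta(\theta,t)\,dt=\begin{cases}1-\dfrac{T-y(T)}{qk_1}=0.6675\ldots&\text{if $\theta$ is high},\\[2ex] 1-\dfrac{1-T-y(1)+y(T)}{(1-q)k_2}=0.6690\ldots&\text{if $\theta$ is low}.\end{cases}
\]

Given $\Theta$, let $I_u^t=1$ independently with probability $\beta(\Theta_u,t)$, and set $C^t_u=I_u^t\Theta_u$. These pairs satisfy the hypotheses of Lemma~\ref{lem:alg}. Let $z(\Theta)$ be an optimal solution of \ref{eq:LP} with capacities $\Theta$. Since each $P_v$ is downward closed, $(I^t_uz_{u,v}(\Theta))_{u,v}$ is feasible for capacities $C^t$. Therefore
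\[
\int_0^1\E[K(C^t)]\,dt\ \ge\ \E\Big[\sum_{u,v}w_{u,v}\,z_{u,v}(\Theta)\int_0^1\beta(\Theta_u,t)\,dt\Big]\ \ge\ 0.667\,\E[K(\Theta)].
\]
Lemmas~\ref{lem:alg} and~\ref{lem:transfer} complete the proof.
\end{proof}

\subsection{Offline Vertex Weights}

When $w_{u,v}=w_u$, Theorem~\ref{thm:relax} lets us apply the following result directly.

\begin{theorem}[\cite{DFM}]\label{thm:DFM}
Let $P\subseteq\R_+^U$ be compact, convex and downward closed, and let $Y(\Theta)\in P$ satisfy $Y(\Theta)\le\Theta$. Regard $u\in U$ as a job of hidden size $\Theta_u$. There is a policy that chooses service rates $s(t)\in P$ for the unfinished jobs, using only past service and completions, under which each job $u$ completes by time $1$ with probability at least $(1-e^{1-e})\E[Y_u(\Theta)]$.
\end{theorem}

\begin{theorem}\label{thm:vertex}
For offline vertex weights and arbitrary edge probabilities and patience values, there is an online probing algorithm which earns at least $(1-e^{1-e}-n^{-1/2})\OPT_n$. The constant $1-e^{1-e}$ is optimal.
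\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:DFM} with $P=\sum_vr_vP_v$ and $Y(\Theta)=\sum_vz_v(\Theta)$, where $z(\Theta)$ is optimal for \ref{eq:LP}. Run the policy, reporting matches to it as completions. At time $t$, write $s(t)=\sum_vs_v(t)$ with $s_v(t)\in r_vP_v$, and let an arrival of type $v$ probe a random string realizing $s_v(t)/r_v$.

Each unmatched $u$ is then matched at a rate equal to its service rate. By memorylessness, this is also the rate at which job $u$ completes. So matching times and completion times have the same joint law, and the expected reward is at least
\[
(1-e^{1-e})\sum_uw_u\E[Y_u(\Theta)]=(1-e^{1-e})\E[K(\Theta)].
\]
Now apply Lemma~\ref{lem:transfer}. The upper bound of $1-e^{1-e}$ holds already for classical unweighted inputs \cite{CGPV}.
\end{proof}

Unlike Algorithm~\ref{alg:main}, this algorithm is not known to run in polynomial time.

\section{Substitutable Types: The Optimal Ratio}

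Write $\vee$ and $\wedge$ for coordinatewise maximum and minimum. We call a type $v$ \textbf{substitutable} if $f_v$ is submodular, that is,
\[
f_v(d\vee d')+f_v(d\wedge d')\le f_v(d)+f_v(d')\qquad\text{for all }d,d'\in\R_+^U .
\]

\begin{proposition}\label{prop:examples}
A type $v$ is substitutable in each of the following cases:
\begin{enumerate}
\item[(a)] $\ell_v=1$;
\item[(b)] $\ell_v\ge|U|$;
\item[(c)] $p_{u,v}\in\{0,p_v\}$ for all $u$ and some $p_v$, with $\ell_v$ arbitrary.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), $f_v(d)=\max_up_{u,v}(w_{u,v}-d_u)^+$. Thus $f_v(d\wedge d')=\max\{f_v(d),f_v(d')\}$ and $f_v(d\vee d')\le\min\{f_v(d),f_v(d')\}$.

In the other two cases, delete the edges of probability $0$. Set $g(S)=1-\prod_{u\in S}(1-p_{u,v})$ in case (b), and $g(S)=1-(1-p_v)^{\min\{|S|,\ell_v\}}$ in case (c). In both, $g$ is submodular, and no string produces a match in $S$ with probability above $g(S)$.

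For $\tau>0$, let $S_\tau(d)=\{u:w_{u,v}-d_u>\tau\}$. Probing the vertices with $w_{u,v}>d_u$ in decreasing order of $w_{u,v}-d_u$, as far as patience allows, attains $g(S_\tau(d))$ for all $\tau$ at once. Hence $f_v(d)=\int_0^\infty g(S_\tau(d))\,d\tau$. The claim follows because $S_\tau$ maps $\wedge$ to union and $\vee$ to intersection.
\end{proof}

Classical inputs fall under case (c). Different types in one input may fall under different cases.

\subsection{Defining the Constant}

A \textbf{schedule} is a measurable function $\beta:(0,1]\times[0,1]\to[0,1]$ such that
\begin{equation}\label{eq:schedule}
\rho\,\beta(\rho,t)\ \le\ a(t):=1-\int_0^t\!\int_0^1\beta(\rho',s)\,d\rho'\,ds\qquad\text{for all }\rho,t .
\end{equation}
Its \textbf{value} is $\inf_\rho\int_0^1\beta(\rho,t)\,dt$. We define $c^*$ as the supremum of the values of all schedules.

One may read $a(t)$ as the fraction of offline vertices still available. An arrival of \emph{level} $\rho$ needs a $\rho$ fraction of them to work at full efficiency, and $\beta(\rho,t)$ is its efficiency at time $t$. Every schedule satisfies
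\begin{equation}\label{eq:ode}
-a'\le\int_0^1\min\{1,a/\rho\}\,d\rho=a(1-\ln a).
\end{equation}
It follows that $a\ge e^{1-e}$ and $-a'/a\le e$. With equality, \eqref{eq:ode} is the equation behind the unweighted bound of \cite{CGPV,DFM}.

\begin{lemma}\label{lem:numerics}
There is an explicit schedule of value $0.7$, and $c^*\le0.703$.
\end{lemma}

The proof is in Appendix~\ref{app:deferred}.

\subsection{Improving the Competitive Ratio}

\begin{theorem}\label{thm:subst}
Let $\beta$ be a schedule of value $c$, and let $h=-a'/a$. If all types are substitutable, then Algorithm~\ref{alg:main} earns at least $c\,\E[K(\Theta)]$. Hence the ratio $c-n^{-1/2}$ is attainable on $n$ arrivals for every $c<c^*$, and for $c=0.7$.
\end{theorem}

Let $\partial_uK$ denote the right partial derivative of $K$. We first pass submodularity from prices to capacities by a standard lattice argument.

\begin{lemma}\label{lem:submod}
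If all types are substitutable, then $K$ is submodular, and $\partial_uK(C)\ge\partial_uK(C')$ whenever $C\le C'$.
\end{lemma}

\begin{proof}
Take any $C,C'$, and let $d,d'$ attain the minimum in \eqref{eq:dual} for them. Use $d\wedge d'$ to bound $K(C\vee C')$, and $d\vee d'$ to bound $K(C\wedge C')$. By the rearrangement inequality in each coordinate,
\[
(C\vee C')\cdot(d\wedge d')+(C\wedge C')\cdot(d\vee d')\le C\cdot d+C'\cdot d'.
\]
Together with the submodularity of each $f_v$, this gives $K(C\vee C')+K(C\wedge C')\le K(C)+K(C')$. So $\partial_uK$ is non-increasing in the coordinates other than $u$. It is non-increasing in coordinate $u$ by concavity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subst}]
We raise all capacities together along the path $x\mapsto\Theta\wedge x\one$, and record the marginal value of each vertex. Let $\gamma_u(x)$ be $\partial_uK$ evaluated at the vector with coordinate $u$ equal to $x$ and each other coordinate $u'$ equal to $\min\{\Theta_{u'},x\}$. Then $\gamma_u(x)$ is independent of $\Theta_u$, and it equals $\partial_uK(\Theta\wedge x\one)$ when $x<\Theta_u$.

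By submodularity, the right derivative of $x\mapsto K(\Theta\wedge x\one)$ is at most $\sum_{u:\Theta_u>x}\gamma_u(x)$. Thus
\begin{equation}\label{eq:upper}
\E[K(\Theta)]\le\sum_u\int_0^\infty e^{-x}\,\E[\gamma_u(x)]\,dx .
\end{equation}

Now fix $t$ and define
\[
I_u^t=\one[\Theta_u>-\ln a(t)],\qquad \alpha(x)=\frac{\beta(e^{-x},t)}{\min\{1,a(t)e^x\}},\qquad Y_u(x)=I^t_u\int_0^{\min\{x,\Theta_u\}}\alpha(s)\,ds .
\]
By \eqref{eq:schedule}, $0\le\alpha\le1$. Since $\Pb[I^t_u=1,\ \Theta_u>x]=\min\{e^{-x},a(t)\}$, we have
\begin{equation}\label{eq:rate}
\E\big[I_u^t\,\one[\Theta_u>x]\,\alpha(x)\big]=e^{-x}\beta(e^{-x},t).
\end{equation}
Set $C^t_u=Y_u(\infty)$. The pair $(I_u^t,C_u^t)$ is a function of $\Theta_u$ alone, and \eqref{eq:rate} gives $\E[C_u^t]=\int_0^1\beta(\rho,t)\,d\rho=-a'(t)$. So Lemma~\ref{lem:alg} applies.

The directional derivatives of a concave function are superadditive in the direction. Also $Y(x)\le\Theta\wedge x\one$. By Lemma~\ref{lem:submod}, for almost every $x$,
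\[
\frac{d}{dx}K(Y(x))\ \ge\ \sum_uY_u'(x)\,\partial_uK(Y(x))\ \ge\ \sum_uI_u^t\,\one[\Theta_u>x]\,\alpha(x)\,\gamma_u(x).
\]
Integrate over $x$ and take expectations. By \eqref{eq:rate} and the independence of $\gamma_u(x)$ and $\Theta_u$,
\[
\E[K(C^t)]\ge\sum_u\int_0^\infty\beta(e^{-x},t)\,e^{-x}\,\E[\gamma_u(x)]\,dx .
\]
Finally, integrate over $t$ and compare with \eqref{eq:upper} to get $\int_0^1\E[K(C^t)]\,dt\ge c\,\E[K(\Theta)]$. The last statement of the theorem follows from Lemmas~\ref{lem:transfer} and~\ref{lem:numerics}.
\end{proof}

\subsection{A Matching Negative Result}

\begin{theorem}\label{thm:hard}
For every $c>c^*$, there is a sequence of inputs with $n\to\infty$ on which every online probing algorithm earns at most $(c+o(1))\OPT_n$. In each input all edges have the same probability, so all types are substitutable.
\end{theorem}

\begin{proof}
Choose $k\ge2$ with $c/(1+3/k)>c^*$. We first select weights, then build the inputs, and then bound the benchmark and the algorithm.

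\emph{The weights.} Consider measurable functions $\beta_1,\dots,\beta_{k-1}:[0,1]\to[0,1]$ with
\begin{equation}\label{eq:discrete}
\frac ik\,\beta_i(t)\le1+\frac1k-S(t)\quad\text{for all }i,t,\qquad S(t):=\frac1k\sum_{j=1}^{k-1}\int_0^t\beta_j(s)\,ds .
\end{equation}
Let $\mathcal S\subseteq\R^{k-1}$ be the convex set of the resulting vectors $(\int_0^1\beta_i)_i$.

Given such functions, let $i(\rho)$ be the element of $\{1,\dots,k-1\}$ closest to $\lfloor k\rho\rfloor$, and set $\beta(\rho,t)=\beta_{i(\rho)}(t)/(1+3/k)$. We have $\rho\le(i(\rho)+1)/k$. The set of $\rho$ with $i(\rho)=i$ has measure $2/k$ for $i=1$, and $1/k$ otherwise. Hence
\[
\rho\,\beta(\rho,t)\le\frac{1+2/k-S(t)}{1+3/k}=1-\frac{S(t)+1/k}{1+3/k}\le a(t),
\]
so $\beta$ is a schedule. By the choice of $k$, no vector in $\mathcal S$ has all coordinates above $c$. Separating $\mathcal S$ from this open orthant gives a non-zero $w\ge0$ with
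\begin{equation}\label{eq:sep}
w\cdot y\le c\,|w|\qquad\text{for all }y\in\mathcal S .
\end{equation}

\emph{The inputs.} Let $m$ be a large multiple of $k!$, let $|U|=m$, and let $p=m^{-2}$. For $i=1,\dots,k-1$, type $i$ has patience $\ell_i=im/k$ and rate $r_i=1/(ip)$. It has an edge of probability $p$ and weight $w_i$ to every offline vertex. Then $n=\sum_ir_i$ is an integer, $n\ge k$, and $r_ip\ell_i=m/k$.

\emph{The benchmark.} Process the types in the order $k-1,\dots,1$, leaving a type as soon as it has $m/k$ matches. While type $i$ is processed, at least $\ell_i$ offline vertices are unmatched, so each of its vertices succeeds with probability $1-(1-p)^{\ell_i}$. Its number of matches is therefore the minimum of $m/k$ and a binomial variable of mean $(1-o(1))m/k$. Thus $\OPT_n\ge(1-o(1))\frac mk|w|$ as $m\to\infty$.

\emph{The algorithm.} Let $A_j$ be the unmatched set before arrival $j$, and let $\pi_{i,j}$ be the probability that arrival $j$ has type $i$ and is matched. Then
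\[
\pi_{i,j}\le\frac{r_i}n\,p\,\E\big[\min\{\ell_i,|A_j|\}\big]\le\frac m{kn}\min\Big\{1,\frac ki\cdot\frac{\E|A_j|}m\Big\}.
\]
Set $\beta_i(t)=kn\,\pi_{i,j}/m$ for $t\in[(j-1)/n,j/n)$. For such $t$,
\[
\E|A_j|/m=1-S((j-1)/n)\le1-S(t)+1/n ,
\]
so \eqref{eq:discrete} holds. The algorithm earns $\frac mk\sum_iw_i\int_0^1\beta_i$, which is at most $c\frac mk|w|$ by \eqref{eq:sep}.
\end{proof}

\section{Conclusion and Open Problems}

We have shown that $1-1/e$ is not the optimal ratio for known i.i.d.\ arrivals with patience. With vertex weights, probing does not lower the optimal asymptotic ratio at all. With edge weights and substitutable types, the optimal asymptotic ratio is $c^*$.

The natural remaining question is whether $c^*$ is attainable for all types. We have not settled this, and prove only that the optimal asymptotic ratio lies in $[0.667,c^*]$. The proof of Theorem~\ref{thm:subst} does not extend as it stands, because substitutability can fail at patience $2$.

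\begin{example}
Let $\ell_v=2$, and let three edges have probabilities $\frac12,1,\frac1{10}$. Write $F(s,t)$ for $f_v(d)$ when $w_v-d=(4,s,t)$. Then $F(3,0)=3.5$, $F(4,0)=4$, $F(3,10)=3.7$ and $F(4,10)=4.6$. So $F(3,0)+F(4,10)>F(4,0)+F(3,10)$.
\end{example}

The inputs of Theorem~\ref{thm:hard} use intermediate patience values. For classical inputs alone, or unit or full patience alone, the optimal ratio lies between $c^*$ and the bound $0.703$ of \cite{HSY}. It would be interesting to know whether it exceeds $c^*$.

Finally, our results do not address the two $1-1/e$ ratios of \cite{BMR} for a known stochastic graph. There each vertex arrives exactly once, and Algorithm~\ref{alg:main} does not apply directly.

\appendix

\section{Relaxing the Committal Benchmark}\label{app:relax}

We prove Theorem~\ref{thm:relax} by letting the rates vary. Call a function $g$ on $\R_+^V$ \textbf{expandable} if
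\[
g(\lambda)=e^{-|\lambda|}\sum_{k\in\mathbb Z_+^V}\hat g(k)\prod_v\frac{\lambda_v^{k_v}}{k_v!},
\]
where the series converges absolutely for all $\lambda$. Equivalently, $g$ extends to an entire function. The \textbf{Poisson coefficients} $\hat g(k)$ are unique, and $g(\lambda)$ is their mean when the $k_v$ are independent Poisson variables with means $\lambda_v$. The constant function $1$ has all coefficients equal to $1$. The derivative $\partial g/\partial\lambda_v$ has coefficients $\hat g(k+e_v)-\hat g(k)$.

\subsection{A Positivity Lemma}

We use Minkowski's theorem \cite[Section 5.1]{Sch}. If $Q_1,\dots,Q_s$ are non-empty compact convex subsets of a Euclidean space, then the volume of $\sum_i\lambda_iQ_i$ is a polynomial in $\lambda\in\R_+^s$ with non-negative coefficients.

\begin{lemma}\label{lem:positive}
Let $A$ be a non-empty finite set and let $Z\subseteq A$. For $v\in V$, let $F_v$ be a non-empty polytope in $\{x\in\R_+^A:|x|\le1\}$. Then
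\[
q(\lambda):=\int_{\sum_v\lambda_vF_v+\mathrm{cone}\{e_u:u\in Z\}}e^{-|\theta|}\,d\theta
\]
is expandable, and its Poisson coefficients are non-negative.
\end{lemma}

\begin{proof}
First let $Z=\emptyset$. For $j\ge0$, define the polytope
\[
F_v^{(j)}=\{(x,y)\in F_v\times\R_+^j:|x|+|y|\le1\}.
\]
We claim that
\[
\sum_v\lambda_vF_v^{(j)}=\Big\{(\theta,y):\theta\in\sum_v\lambda_vF_v,\ y\in\R_+^j,\ |y|\le|\lambda|-|\theta|\Big\}.
\]
The inclusion from left to right is clear. For the other, write $\theta=\sum_v\lambda_vx_v$ with $x_v\in F_v$, and split $y$ among the indices $v$ in proportion to $\lambda_v(1-|x_v|)$.

The fibre over $\theta$ is a simplex of volume $(|\lambda|-|\theta|)^j/j!$. Summing over $j$ gives
\[
e^{|\lambda|}q(\lambda)=\sum_{j\ge0}\mathrm{Vol}_{|A|+j}\Big(\sum_v\lambda_vF_v^{(j)}\Big).
\]
By Minkowski's theorem, the right side is a power series with non-negative coefficients. It is finite on $\R_+^V$, so it converges absolutely everywhere.

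For general $Z$, let $q_M$ be defined as $q$ is, with the cone replaced by $M\sum_{u\in Z}[0,e_u]$. Apply the first case with the segments $[0,e_u]$ as additional polytopes, and fix their multipliers at $M$. This shows that $e^{|\lambda|}q_M(\lambda)$ is a power series $\sum_kb_M(k)\lambda^k$ with non-negative coefficients.

Since $q_M\le1$, we have $b_M(k)\le e^{R|V|}R^{-|k|}$ for every $R>0$. Pass to a sequence $M\to\infty$ along which every $b_M(k)$ converges. As $q_M\uparrow q$, dominated convergence shows that $e^{|\lambda|}q(\lambda)$ is the power series with the limiting coefficients.
\end{proof}

\subsection{Dominating the Dynamic Program}

For a type $v$ with $\ell_v\ge1$ and a vertex $u\in U$, let $v\setminus u$ be the type obtained by setting $p_{u,v}=0$ and lowering the patience by one. It describes what remains of $v$ after a failed probe of $u$. Add finitely many types of rate zero to $V$, so that $V$ is closed under this operation.

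For $A\subseteq U$, let $P_v^A$ be the set of vectors in $P_v$ supported on $A$. For $d\in\R_+^A$, let $f_v^A(d)=\max_{x\in P_v^A}(w_v-d)\cdot x$, which is non-negative. Let $K_A(\lambda,\theta)$ be the value of \ref{eq:LP} on the offline set $A$, with rates $\lambda$ and capacities $\theta\in\R_+^A$. Set $L_A(\lambda)=\E[K_A(\lambda,(\Theta_u)_{u\in A})]$, so that $L_\emptyset=0$.

\begin{lemma}\label{lem:prices}
Each $L_A$ is expandable. Its Poisson coefficients $\Psi(k,A)$ are non-negative. Moreover, for every $k$ and non-empty $A$, there is a finitely supported probability distribution $\mu_{k,A}$ on $\R_+^A$ such that, for all $v\in V$ and $u\in A$,
\begin{align}
\Psi(k+e_v,A)-\Psi(k,A)&=\E_{d\sim\mu_{k,A}}[f^A_v(d)],\label{eq:addv}\\
\Psi(k,A)-\Psi(k,A\setminus\{u\})&=\E_{d\sim\mu_{k,A}}[d_u].\label{eq:remu}
\end{align}
\end{lemma}

\begin{proof}
Fix a non-empty $A$. As in \eqref{eq:dual},
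\[
K_A(\lambda,\theta)=\min_{d\ge0}\Big\{\theta\cdot d+\sum_v\lambda_vf_v^A(d)\Big\}.
\]
This is a linear program over the pointed polyhedron $\{(d,s):d\ge0,\ s_v\ge f_v^A(d)\ \forall v\}$, which does not depend on $(\lambda,\theta)$. So a fixed finite set $\mathcal D$ of vectors $d$ always contains a minimizer.

Let $F_v(d)$ be the face of $P_v^A$ on which $f_v^A(d)$ is attained. By complementary slackness, $d$ is a minimizer exactly when
\[
\theta\in\sum_v\lambda_vF_v(d)+\mathrm{cone}\{e_u:d_u=0\}.
\]
Let $q_d(\lambda)$ be the probability of this event when $\theta=(\Theta_u)_{u\in A}$. By Lemma~\ref{lem:positive}, $q_d$ is expandable with non-negative coefficients.

For fixed $\lambda$, ties between distinct elements of $\mathcal D$ occur only on finitely many hyperplanes of $\theta$. Hence $\sum_{d\in\mathcal D}q_d=1$, and $\mu_{k,A}(d):=\hat q_d(k)$ is a probability distribution on $\mathcal D$.

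Away from ties, $\partial K_A/\partial\lambda_v=f_v^A(d)$ and $\partial K_A/\partial\theta_u=d_u$, where $d$ is the minimizer. Since $K_A$ is Lipschitz, for strictly positive $\lambda$ we get
\begin{equation}\label{eq:derivs}
\frac{\partial L_A}{\partial\lambda_v}=\sum_{d\in\mathcal D}q_d\,f_v^A(d),\qquad L_A-L_{A\setminus\{u\}}=\sum_{d\in\mathcal D}q_d\,d_u .
\end{equation}
The second identity applies $\E[\phi(\Theta_u)]-\phi(0)=\E[\phi'(\Theta_u)]$ in coordinate $u$. It also uses that giving $u$ capacity zero is the same as deleting it.

As $L_A(0)=0$, we have $L_A(\lambda)=\int_0^1\lambda\cdot\nabla L_A(s\lambda)\,ds$. By the first identity and continuity, $L_A$ extends to an entire function. Comparing Poisson coefficients in \eqref{eq:derivs} gives \eqref{eq:addv} and \eqref{eq:remu}. Finally, $\Psi(0,A)=L_A(0)=0$, so $\Psi\ge0$ by \eqref{eq:addv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
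We may assume that the benchmark never probes an edge with a matched endpoint. Such a probe reveals only an independent bit that has no further effect. The benchmark's state is then a pair $(k,A)$, where $A$ is the set of unmatched offline vertices and $k_v$ counts the unmatched online vertices whose remaining type is $v$.

We show that its expected future reward is at most $\Psi(k,A)$, by induction on the total remaining patience. If it stops, this holds because $\Psi\ge0$.

Otherwise, suppose it probes $u\in A$ from a vertex of type $v$. Write $k=k'+e_v$ and $p=p_{u,v}$. Placing $u$ in front of a string for $v\setminus u$ that omits $u$ gives a string for $v$. So for every $d$,
\[
f_v^A(d)\ge p\,(w_{u,v}-d_u)+(1-p)\,f^A_{v\setminus u}(d).
\]
Average this over $d\sim\mu_{k',A}$, substitute \eqref{eq:addv} and \eqref{eq:remu}, and add $\Psi(k',A)$ to both sides. The result is
\[
\Psi(k,A)\ \ge\ p\,\big(w_{u,v}+\Psi(k',A\setminus\{u\})\big)+(1-p)\,\Psi(k'+e_{v\setminus u},A).
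\]
By induction, the right side bounds the expected reward from this probe onwards. This proves the claim.

In the Poisson model the initial counts $k_v$ are independent Poisson variables with means $r_v$. Therefore $\E[\OPT_N]\le\E[\Psi(k,U)]=L_U(r)=\E[K(\Theta)]$.
\end{proof}

\section{Deferred Proofs}\label{app:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
For $m<m'$ we have
\begin{equation}\label{eq:scaling}
\frac m{m'}\OPT_{m'}\le\OPT_m\le\OPT_{m'} .
\end{equation}
The second inequality is clear. For the first, add $m'-m$ simulated vertices to the $m$ real ones, shuffle them, run the benchmark, and keep the real part of its matching.

Given $n$ real arrivals, draw $N$ and the Poisson arrival times. If $N>n$, designate a uniformly random set of $N-n$ times as simulated, and sample their types and edge states privately. Assign the real arrivals in order to the other times, and pass on any that are left over. Run the Poisson algorithm, and let $R$ be its total reward, real and simulated.

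Given $N$, the run is independent of which times are simulated. So the expected real reward is $\E[R\min\{1,n/N\}]$. Let
\[
\delta=\E[(N-n)^+]/n=\E[(n-N)^+]/n\le\frac1{2\sqrt n}.
\]
By Theorem~\ref{thm:relax} and \eqref{eq:scaling}, $\E[R]\ge c\,\E[\OPT_N]\ge c(1-\delta)\OPT_n$. For $N>n$ we have $\E[R\mid N]\le\OPT_N\le(N/n)\OPT_n$, so the simulated reward is at most $\delta\,\OPT_n$ in expectation. The real reward is therefore at least $(c-2\delta)\OPT_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:numerics}]
Let $E_1(x)=\int_x^\infty s^{-1}e^{-s}\,ds$ be the exponential integral.

\emph{Lower bound.} Put $y_0=1-\ln0.9094=1.094970\ldots$, and define
\[
b(t)=\begin{cases}0.9994-t^2&\text{if }0\le t\le0.3,\\ \exp(1-y_0e^{t-0.3})&\text{if }0.3\le t\le1.\end{cases}
\]
Then $b(0.3)=0.9094$ and $b(1)=0.29969\ldots$, and $b'=-b(1-\ln b)$ on $[0.3,1]$. Also
\[
J:=\int_{0.3}^1b(t)\,dt=e\big(E_1(y_0)-E_1(y_0e^{0.7})\big)=0.4093\ldots,
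\]
so $\int_0^1b=0.29082+J>0.7$. For each $\rho$ we can therefore choose $t_\rho\ge0$ with $\int_{t_\rho}^1\min\{1,b(t)/\rho\}\,dt=0.7$. Set
\[
\beta(\rho,t)=\min\{1,b(t)/\rho\}\,\one[t\ge t_\rho].
\]
This is a schedule of value $0.7$ provided that $a\ge b$, that is, provided
\begin{equation}\label{eq:Q}
Q(t):=\int_0^1\Big(0.7-\int_t^1\min\{1,b(s)/\rho\}\,ds\Big)^+d\rho\ \le\ 1-b(t).
\end{equation}

For $t\ge0.3$, the expression in parentheses is non-negative. The identity in \eqref{eq:ode} then gives $Q(t)=0.7-b(t)+b(1)\le1-b(t)$.

For $t\le0.3$, define
\[
\psi(\rho)=\int_{0.3}^1(1-b(s)/\rho)^+\,ds,\qquad \tilde Q(t)=\int_0^1(\psi(\rho)+t-0.3)^+\,d\rho .
\]
We have $\int_0^1(1-b/\rho)^+d\rho=1-b+b\ln b\le(1-b)^2/(1+b)$. Hence
\begin{equation}\label{eq:Qtilde}
Q(t)\le\tilde Q(t)+\frac1{1.9}\int_0^{0.3}(0.0006+s^2)^2\,ds\le\tilde Q(t)+0.0003 .
\end{equation}

Next we show that $0\le\psi'\le\frac12$. The function $\psi$ vanishes for $\rho\le b(1)$. For larger $\rho$,
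\[
\psi'(\rho)=\rho^{-2}H(\min\{\rho,0.9094\}),\qquad H(\rho):=\int_{b(1)}^\rho\frac{dx}{1-\ln x}.
\]
Since $1/(1-\ln x)\ge x$, the function $H(\rho)-\rho^2/2$ is non-decreasing. At $\rho=0.9094$ it equals $J-0.9094^2/2<0$. This proves the bound on $\psi'$.

Let $t_1=0.3-\psi(1)=J-0.4>0$, so that $\tilde Q=0$ on $[0,t_1]$. On $(t_1,0.3)$, the derivative $\tilde Q'(t)$ is the measure of $\{\rho:\psi(\rho)>0.3-t\}$. This grows at rate at least $2$, because $\psi'\le\frac12$. So $\tilde Q(t)-t^2$ is convex on $[t_1,0.3]$. It is negative at $t_1$, and at $0.3$ it equals
\[
0.7-b(0.3)+b(1)-0.09\le0.0003 .
\]
Thus $\tilde Q(t)\le t^2+0.0003$ on $[0,0.3]$. With \eqref{eq:Qtilde}, this gives $Q(t)\le t^2+0.0006=1-b(t)$, which proves \eqref{eq:Q}.

\emph{Upper bound.} Suppose that a schedule has value at least $0.703$. Then $a(1)\le0.297$, and taking $\rho=1$ in \eqref{eq:schedule} gives $\int_0^1a\ge0.703$. By \eqref{eq:ode}, the function $y=1-\ln a$ satisfies $y'\le y$. Hence $y(t)\ge y(1)e^{t-1}\ge2.214\,e^{t-1}$. Since also $a\le1$,
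\[
\int_0^1a(t)\,dt\le1-\ln2.214+e\big(E_1(1)-E_1(2.214)\big)=0.7023\ldots,
\]
a contradiction.
\end{proof}

\section{Extended Related Works}\label{app:related}

Feldman et al.~\cite{FMMM} introduced the classical known i.i.d.\ problem. Huang and Shu~\cite{HS} developed the Poisson model together with a stronger LP for it. With edge weights and integral arrival rates, Brubach et al.~\cite{BSSX16} obtained a classical ratio of $0.705$. They also obtained $1-1/e$ for unit patience and arbitrary rates. The algorithms of \cite{Yan24,FQWZ,Yan25} are measured against the Jaillet--Lu LP, for which $0.663$ is an upper bound \cite{Yan25}.

The closest work to ours is that of D\"utting, Feldman and Molina~\cite{DFM}. They prove that $\E[\OPT_N]=\E[K(\Theta)]$ for classical inputs with arbitrary edge weights, and they suggest this identity as a route to weighted guarantees. Theorem~\ref{thm:relax} extends one direction of it to probing, by a different method. For classical inputs, their identity can replace Theorem~\ref{thm:relax} in our proofs.

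Exponential thresholds for offline vertices go back to Mehta and Panigrahi~\cite{MP}. Conditional expectations of offline solutions, which underlie the Jensen step in Lemma~\ref{lem:alg}, are used in \cite{TWW,DFM}. A connection between matchings and volumes of Minkowski sums of simplices appears in the work of Postnikov~\cite{Post}.

Among neighbouring models, Chen, Huang, Li and Tang~\cite{CHLT} obtain $0.641$ for classical non-identical arrivals in random order. Peng and Tang~\cite{PT} obtain $0.698$ for a known graph with full patience, when the algorithm chooses the order of the probes. Udwani~\cite{Udw} beats $1/2$ for unit patience and vertex weights when the graph is unknown and arrivals are adversarial.

\end{document}
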